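\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bbt}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\del}{\partial}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Rad}{Rad}

\title{The Bipolar Filtration Modulo Topologically Slice Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
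The bipolar filtration $\{\cB_n\}$ of the knot concordance group is defined using disks in definite $4$-manifolds, and is modeled on the solvable filtration $\{\cF_n\}$. We show that the two are far apart, even modulo the subgroup $\cT$ of topologically slice knots. Each $\cF_n$ contains a free abelian group of infinite rank in which no nonzero element bounds a null-homologous, locally flat disk in a definite topological $4$-manifold with trivial first homology. In particular $\cF_n$ has infinite rank modulo $\cB_0+\cT$. The obstruction is a topological counterpart of a theorem of Taubes, and is proved by counting $SO(3)$ representations.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Definite $4$-manifolds are where the smooth and topological categories were first seen to differ. Every definite unimodular form occurs on a closed topological $4$-manifold \cite{FQ}, while only the diagonal ones occur smoothly \cite{Don}. For a knot, the corresponding problem is to decide whether it bounds a null-homologous disk in some definite $4$-manifold. Gauge theory and Floer homology supply many obstructions to a smooth disk. For a locally flat disk, the one obstruction that we know of in the literature is the sign of the Levine--Tristram signature function. This paper gives a new obstruction, which persists at every depth of the Cochran--Orr--Teichner filtration.

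Let $\cC$ be the smooth concordance group and $\cT$ the subgroup of topologically slice knots. Write $\pi^{(n)}$ for the $n$th derived subgroup of a group $\pi$. Following Cochran, Harvey and Horn \cite{CHH}, a knot is \emph{$n$-positive} if it bounds a smooth disk, with exterior $W$, in a smooth simply connected $4$-manifold $V$ with $\del V=S^3$ such that
\begin{itemize}
\item the intersection form of $V$ is positive definite, and
\item $H_2(V)$ has a basis of disjoint embedded surfaces in $W$ whose fundamental groups map into $\pi_1(W)^{(n)}$.
\end{itemize}
These knots form a monoid $\cP_n\subset\cC$. Put $\cN_n=-\cP_n$. The subgroups $\cB_n=\cP_n\cap\cN_n$ are the \emph{bipolar filtration}. Its model is the \emph{solvable filtration} $\{\cF_n\}$ of \cite{COT}. A knot lies in $\cF_n$ if its zero surgery bounds a spin $4$-manifold $W$, inducing an isomorphism on $H_1$, such that $H_2(W)$ has a basis of embedded surfaces $L_i,D_i$ as follows: their normal bundles are trivial, they are disjoint except for one transverse point of each $L_i\cap D_i$, and their fundamental groups map into $\pi_1(W)^{(n)}$.

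The bipolar filtration was designed to be nontrivial on $\cT$, which the solvable filtration cannot see. With $\cT_n=\cB_n\cap\cT$, Cochran and Horn proved that $\cT_0/\cT_1$ has infinite rank \cite{CH}, and Cha and Kim proved the same of $\cT_n/\cT_{n+1}$ for $n\geq2$ \cite{CK}. We ask what the bipolar filtration sees \emph{modulo} $\cT$. The topological obstructions to $n$-bipolarity in \cite{CHH} also obstruct solvability at about the same depth. So one might expect the two filtrations to be comparable modulo $\cT$, and at the very least that $\cF_n\subset\cB_0+\cT$ for large $n$. This turns out to be false.

Call a knot \emph{topologically positive} if it bounds a locally flat disk, trivial in $H_2(V,\del V)$, in a compact oriented topological $4$-manifold $V$ with $\del V=S^3$, $H_1(V;\Z)=0$ and positive definite (possibly zero) intersection form. Define \emph{topologically negative} likewise. Every knot in $\cP_0+\cT$ is topologically positive, and every knot in $\cB_0+\cT$ has both properties. Our main result is:

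\begin{thm}\label{thm:main}
For every $n$, the group $\cF_n$ contains a subgroup isomorphic to $\Z^\infty$ in which no nonzero element is topologically positive or topologically negative. Moreover, every coset of $\cF_n$ in $\cC$ contains knots that are neither topologically positive nor topologically negative.
\end{thm}

\noindent Thus no information that survives in $\cC/\cF_n$, for any $n$, can guarantee that a knot is even topologically slice in a definite $4$-manifold.

The examples are simple. Fix $n\geq1$. For an odd prime $p$ let $T_p$ be the $(2,p)$ torus knot. We put two full twists in $T_p$ along an unknot $\eta_p$ that is homotopically essential in the knot exterior but lies deep in the derived series. Call the result $T_p'$, and set $K_p=T_p'\#-T_p$. We determine exactly which combinations of these knots are topologically negative.

\begin{thm}\label{thm:family}
The knots $K_p$ lie in $\cF_n\cap\cP_n$. A linear combination $\#_p\,n_pK_p$ is topologically negative if and only if $n_p\leq0$ for all $p$. In particular the $K_p$ are linearly independent in $\cC/(\cB_0+\cT)$.
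\end{thm}

Both theorems come from a restriction on fundamental groups. A \emph{definite cobordism} between two knots is a locally flat annulus joining them in a compact oriented topological $4$-manifold $V$, where $\del V=S^3\sqcup-S^3$, $H_1(V;\Z)=0$, the intersection form is definite, and the annulus is trivial in $H_2(V,\del V)$. We write $\Delta_J$ and $\sigma_J$ for the Alexander polynomial and signature function of a knot $J$.

\begin{thm}\label{thm:injective}
Let $p$ be an odd prime, and let $J$ be a knot with $\Delta_J(e^{i\pi/p})\neq0$ and $\sigma_J(e^{i\pi/p})=0$. If $C$ is the exterior of a definite cobordism between $T_p$ and $T_p\#J$, then $\pi_1(S^3-T_p)\to\pi_1(C)$ is injective.
\end{thm}

Taubes proved that there is no smooth, simply connected, definite cobordism from the Poincar\'e sphere to itself \cite{Tau}. That statement is false topologically. Theorem~\ref{thm:injective}, with $J$ the unknot, is an analogue for knots that needs no smooth structure.

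The closest earlier results are smooth. Daemi and Scaduto \cite{DS} and Imori \cite{Imo} used singular instantons to extend $SU(2)$ representations of torus knot groups over smooth concordances; see also \cite{DISST}. Sato found topologically slice knots that bound no smooth null-homologous disk in a definite $4$-manifold \cite{Sato}, and \cite{KMRS,Bro} contain more recent work on such disks. In the topological category, \cite{KMRS} gives an existence criterion in terms of the Seifert form.

Our proof imitates, in finite dimensions, the count of flat connections on a closed-up cobordism due to Furuta and Ohta \cite{FO} and its singular version due to Echeverria \cite{Ech}. The equations for a representation are overdetermined. We discard those on which the intersection form is negative, an idea that we take from the virtual classes of Borisov and Joyce \cite{BJ}. A Chern--Weil identity shows that this creates no new solutions. The count then jumps at a root of the Alexander polynomial, as it does for knot exteriors in the work of Herald \cite{Her} and Heusener--Kroll \cite{HK}. We count modulo $2$, and we do not treat definite manifolds with torsion in $H_1$. Nor do we decide whether $\bigcap_n\cF_n=\cT$.

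\section{$K_p$ lies in $\cF_n\cap\cP_n$}\label{sec:examples}

We first fix some conventions. Locally flat surfaces have normal bundles \cite[Section 9.3]{FQ}, so a definite cobordism in $V$ has an exterior $C$. Its boundary consists of the two knot exteriors, joined by a copy of $T^2\times[0,1]$ that matches meridians and longitudes. The group $H_1(C)\cong\Z$ is generated by a meridian, $H_3(C)=0$, and $H_2(C)\cong H_2(V)$ as inner product spaces.

Write $K_0\succeq K_1$ if there is such a cobordism with $V$ positive definite, $K_0\subset S^3$ and $K_1\subset-S^3$. This is a topological version of relations from \cite{CG,CHH}. It is transitive, by stacking, and it is preserved by adding the same knot to both sides. Concordant knots are related in both directions. Removing a neighborhood of an arc that runs along the annulus turns the annulus into a disk for $K_0\#-K_1$ with the same exterior. Thus $K$ is topologically positive if and only if $K\succeq U$, and topologically negative if and only if $U\succeq K$, where $U$ is the unknot.

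Now fix $n\geq1$ and an odd prime $p$. Let $E_p$ be the exterior of $T_p$ and let $\pi=\pi_1(E_p)$. Since $T_p$ is fibered, $\pi^{(1)}$ is free of rank $p-1$, so $\pi^{(n)}$ is a nonabelian free group. Represent two noncommuting elements of $\pi^{(n)}$ by an embedded wedge of two circles in the interior of $E_p$. Crossing changes of the wedge with itself are homotopies in $E_p$. After making some, we may assume that the wedge is isotopic in $S^3$ to the spine of a once-punctured Heegaard torus. So it is the spine of a once-punctured torus $F\subset E_p$ whose boundary $\eta_p$ is unknotted in $S^3$. The group $\pi_1(F)$ injects into $\pi^{(n)}$, since two noncommuting elements of a free group generate freely. In particular
\begin{equation}\label{eq:eta}
\eta_p\neq1\quad\text{in }\pi_1(E_p).
\end{equation}
Let $T_p'$ be the image of $T_p$ in $S^3_{1/2}(\eta_p)\cong S^3$, and let $K_p=T_p'\#-T_p$.

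\begin{prop}\label{prop:examples}
\ 
\begin{enumerate}
\item $\Delta_{K_p}=\Delta_{T_p}^2$, and $\sigma_{K_p}$ vanishes away from the roots of this polynomial.
\item $K_p\in\cP_n$, and $T_p'\succeq T_p$ by a cobordism in whose exterior $\eta_p\subset E_p$ is null-homotopic.
\item $K_p\in\cF_n$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The map $H_1(F)\to H_1(E_p)$ is zero, so $T_p$ has a Seifert surface disjoint from $F$. Curves on that surface have linking number zero with $\eta_p$. Hence $T_p$ and $T_p'$ have the same Seifert form.

(2) The $1/2$ surgery is $+1$ surgery on the boundaries of two parallel copies of $F$. Let $V$ be the trace of these two surgeries. It is smooth, simply connected and positive definite, and it contains the annulus $T_p\times[0,1]$. The two copies of $F$, capped off by the cores of the handles, are disjoint from each other and from the annulus. They form a basis of $H_2(V)$, and their fundamental groups lie in the $n$th derived subgroup of the exterior. The core of a handle shows that $\eta_p$ is null-homotopic.

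(3) The $1/2$ surgery is also $0$ surgery on $\eta_p$ together with $-2$ surgery on a small meridian of $\eta_p$. The trace of these surgeries is spin. Let $W$ be the exterior of $T_p\times[0,1]$ in it, so that $\del W$ is the zero surgery on $K_p$. Pushing in $F$ and capping it off gives a torus $L\subset W$ with $L\cdot L=0$. The second handle gives a sphere $S\subset W$ with $S\cdot S=-2$ that meets $L$ once; orient it so that $S\cdot L=1$. Let $D$ be the union of $S$ and a parallel copy of $L$, with the double point resolved. Then $D\cdot D=0$, and $L,D$ is a basis of $H_2(W)$ of the required kind.
\end{proof}

\section{Representations over definite cobordisms}\label{sec:reps}

In this section we prove the existence theorem for representations on which everything else rests. Two computations are postponed to the appendices. Let $G=SO(3)$, with Lie algebra $\g$ and an invariant inner product. Let $\bbt\subset G$ be the rotations about a fixed axis, identified with the unit complex numbers. As a representation of $\bbt$ we have $\g=\R\oplus\C$.

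\begin{thm}\label{thm:reps}
Let $\omega_0=e^{i\phi_0}$, $0<\phi_0<2\pi$, be a root of $\Delta_K$ of odd multiplicity. Let $J$ be a knot with $\Delta_J(\omega_0)\neq0$ and $\sigma_J(\omega_0)=0$. Let $C$ be the exterior of a definite cobordism between $K$ and $K\#J$, and let $E\subset\del C$ be the exterior of $K$. Then for every sufficiently small $\delta>0$ there is a homomorphism $\pi_1(C)\to G$ that is nonabelian on $\pi_1(E)$ and sends the meridian to a rotation through $\phi_0-\delta$ or $\phi_0+\delta$.
\end{thm}

\subsection*{Closing up the cobordism}
Orient $C$ so that it is negative definite. Put $\phi_\pm=\phi_0\pm\delta$ and $I=[\phi_-,\phi_+]$. We always write $\omega=e^{i\phi}$, and $\C_\omega$ is the local system on which the meridian acts by $\omega$.

Since $H_1(C)\cong\Z$, the module $H_1(C;\Z[t^{\pm1}])$ is torsion. So, for all but finitely many $\omega$, the manifold $\del C$ is $\C_\omega$-acyclic and $H^*(C,\del C;\C_\omega)$ is concentrated in degree two, where its dimension is $\chi(C)=b_2(C)$. The twisted intersection form then has signature $\sigma(C)\pm\sigma_J(\omega)$. This is the usual four-dimensional formula for the signature function of the zero surgery $\del C$, which holds for topological manifolds \cite{Pow,CNT}. We may therefore take $\delta$ so small that $\Delta_J(\omega)\neq0$ throughout $I$, and so that
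\begin{equation}\label{eq:generic}
\parbox{0.82\textwidth}{for $\phi\in I-\{\phi_0\}$ we have $\Delta_K(\omega)\neq0$, and $H^*(C,\del C;\C_\omega)$ is concentrated in degree two with negative definite intersection form.}
\end{equation}

Let $E'$ be a second copy of $E$. Collapsing the exterior of $J$ to a solid torus gives a degree one map $f$ from the exterior of $K\#J$ to $E'$, which is a homeomorphism on the boundary. It induces an isomorphism on cohomology for every local system on $E'$ in which no eigenvalue of the meridian is a root of $\Delta_J$. All local systems below have this property. Put
\[
D=C\cup_fE',\qquad \del D=E\cup A\cup E',\qquad A=T^2\times[0,1].
\]
With our coefficients, $(C,\del C)\to(D,\del D)$ induces isomorphisms on absolute and relative cohomology. So $(D,\del D)$ satisfies Poincar\'e duality and has the intersection forms of $C$.

Let $X$ be obtained from $D$ by identifying $E$ with $E'$, and let $\del X\cong T^3$ be the image of $A$. By Mayer--Vietoris and the five lemma, $(X,\del X)$ also satisfies Poincar\'e duality with our coefficients. The group $\pi_1(\del X)$ has a basis consisting of the meridian $\mu$, the longitude $\lambda$, and the image $\nu$ of $\mathrm{pt}\times[0,1]$. The classes $\mu$ and $\nu$ form a basis of $H_1(X)$.

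Give $E$ and $E'$ the same cell structure, with one vertex, extending the standard one on the boundary torus. Give $A$ the product structure. Compact topological manifolds have finite homotopy type, so we may replace $D$, rel $\del D$, by a finite complex with no further vertices. We take its further edges to be loops, and base all further cells at the vertex of $E$. Then $X$ has one vertex. Besides $\mu,\lambda,\nu$, it has $a$ edges in $E$ and $b$ others.

\subsection*{The equations}
A point
\[
\rho=(\phi,\ell,u,y,z)\ \in\ \mathcal U:=I\times\bbt\times\bbt\times G^a\times G^b
\]
assigns $\omega,\ell,u$ to $\mu,\lambda,\nu$, assigns $y$ to the other edges of $E$, and assigns $z$ to the remaining edges. The circle $\bbt$ acts on $\mathcal U$ by conjugation. For each $2$-cell $e$ outside $\del X$, let $r_e(\rho)\in G$ be the value of its attaching word. The set $Z\subset\mathcal U$ on which every $r_e=1$ is compact and semialgebraic. It consists of the representations of $\pi_1(X)$ that send $\pi_1(\del X)$ into $\bbt$, with $\phi\in I$.

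For $\rho\in Z$ consider the cellular cochain complex $C^*=C^*(X,\del X;\g_\rho)$. Its underlying vector spaces do not depend on $\rho$. Define an equivariant map
\[
s\colon\mathcal U\to C^2,\qquad s(\rho)(e)=\tfrac12\bigl(r_e(\rho)-r_e(\rho)^{-1}\bigr)\in\g .
\]
Near $Z$, the zero set of $s$ is $Z$. By Fox calculus, the derivative of $s$ at $\rho\in Z$ is the coboundary map on those $1$-cochains of $X$ that take values in $\R\subset\g$ on $\del X$.

A diagonal approximation and the fundamental class give a symmetric form $Q_\rho$ on $C^2$, depending continuously and equivariantly on $\rho\in Z$. On the space $Z^2_\rho$ of cocycles it is the intersection form. By duality, its radical $\Rad_\rho\subset Z^2_\rho$ consists of the cocycles that are coboundaries in $C^*(X;\g_\rho)$.

We need some linear algebra. Let $d\colon V\to V'$ be a linear map and $Q$ a symmetric or Hermitian form on $V$. Call $N\subset V$ \emph{negative} if $Q$ is negative definite on $N\cap\ker d$. The largest dimension of a negative subspace is
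\[
n^-=(\text{negative index of }Q|_{\ker d})+\rk d.
\]
Call a negative subspace of this dimension \emph{admissible}. Then $N+\ker d=V$, and $N\cap\ker d$ is a maximal negative definite subspace of $\ker d$. Let $\Rad$ be the radical of $Q|_{\ker d}$.

\begin{lem}\label{lem:linear}
Suppose that $(d,Q)$ varies continuously over a compact metric space, and that $\rk d-\dim\Rad$ is constant. Then $n^-$ is locally constant. There is a continuous family of admissible subspaces, and it is unique up to homotopy through such families. The same holds equivariantly.
\end{lem}

\begin{proof}
Being negative is an open condition, so $n^-$ is lower semicontinuous. So is the number $n^+$ defined using $-Q$. Their sum is $\dim V+\rk d-\dim\Rad$, which is constant, so each is locally constant.

Choose inner products and put $Q_\tau(v)=Q(v)-\tau|dv|^2$. A subspace is negative if and only if $Q_\tau$ is negative definite on it for large $\tau$. By compactness, for large $\tau$ the form $Q_\tau$ has exactly $n^-$ negative eigenvalues at every point. The sums of the corresponding eigenspaces form a continuous admissible family. Given any other admissible family, we may take $\tau$ so large that $Q_\tau$ is negative definite on it everywhere. It is then the graph of a linear map from the first family to its orthogonal complement. Scaling that map to zero gives the homotopy.
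\end{proof}

Lemma~\ref{lem:linear} applies to $d\colon C^2\to C^3$ and $Q_\rho$ over $Z$. To see this, put $h^j=\dim H^j(X;\g_\rho)$. By duality $H^3(C^*)$ and $H^4(C^*)$ have dimensions $h^1$ and $h^0$, and the higher groups vanish. Hence $\rk d=h^0-h^1+\text{const}$. On the other hand, $\Rad_\rho$ is the image under the coboundary of the $1$-cochains of $X$ that restrict to cocycles on $\del X$. Since $\omega\neq1$, these form a space of constant dimension. The kernel is the space of $1$-cocycles of $X$, which has dimension $3+h^1-h^0$. So $\dim\Rad_\rho=h^0-h^1+\text{const}$ as well.

The following fact replaces the statement that an anti-self-dual connection of charge zero is flat. It is proved in Appendix~\ref{app:isotropy}.

\begin{lem}\label{lem:isotropy}
Suppose that $\rho_i\to\rho\in Z$, that $s(\rho_i)\neq0$, and that $s(\rho_i)/|s(\rho_i)|\to v$. Then $v\in Z^2_\rho$ and $Q_\rho(v,v)=0$.
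\end{lem}

The fixed points of $\bbt$ in $Z$ are the representations into $\bbt$. They form an annulus $\cA=I\times\bbt$ with coordinates $(\phi,u)$. The action on $Z-\cA$ is free. Indeed, a representation with nontrivial stabilizer has image in $O(2)$. Its image in $O(2)/\bbt$ is trivial, because $H_1(X)$ is generated by curves in $\del X$.

Let $Z_0$ be the connected component of $Z$ that contains $\cA$. Choose an equivariant admissible family over $Z_0$. Since admissibility is an open condition, we may take it to be the restriction of a smooth invariant subbundle $N$ of the trivial bundle $C^2$, defined over an invariant neighborhood $\mathcal U_0$ of $Z_0$. Let $\bar s$ be the section of $\cO=C^2/N$ induced by $s$. If $\mathcal U_0$ is small enough, then
\begin{equation}\label{eq:zeros}
\bar s^{-1}(0)=Z_0 .
\end{equation}
Otherwise there would be points $\rho_i\to\rho\in Z_0$ with $0\neq s(\rho_i)\in N$. Lemma~\ref{lem:isotropy} would then give a unit vector $v\in N\cap Z_\rho^2$ with $Q_\rho(v,v)=0$, which is impossible. The same argument applies uniformly along a homotopy of admissible families.

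\subsection*{Representations that are abelian on $E$}
There is an exact sequence of complexes
\[
0\to\cV^*\to C^*\to\cE^*\to0,\qquad \cV^*=C^*(D,\del D;\g_\rho),\quad \cE^*=C^*(E,\del E;\g_\rho).
\]
Sorting the cells gives $C^2=\cV^2\oplus\cE^2$ and $s=(s_D,s_E)$. Here $s_E$ depends only on $(\phi,\ell,y)$. The component $s_D$ depends on $u$ only through $uyu^{-1}$, because the edges of $E'$ are joined to the base point along $\nu$.

If $\rho\in Z$ is abelian on $\pi_1(E)$, then its restriction to $E$ factors through $H_1(E)$. So $\ell=1$, and $y$ is a point $y_\phi\in\bbt^a$ determined by $\phi$.

\begin{lem}\label{lem:abelian}
Let $\rho\in Z$ be abelian on $\pi_1(E)$, with $\phi\neq\phi_0$.
\begin{enumerate}
\item The derivative of $s_E$ with respect to $(\ell,y)$ is an isomorphism onto $Z^2(\cE)$.
\item $Z^2_\rho=Z^2(\cV)\oplus R$, where $R\subset\Rad_\rho$ maps isomorphically to $Z^2(\cE)$.
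\item If $N_D\subset\cV^2$ is admissible for the intersection form of $D$, and $N_E\subset\cE^2$ is a complement to $Z^2(\cE)$, then $N_D\oplus N_E$ is admissible at $\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
Split the coefficients on $E$ as $\R\oplus\C_\omega$, and note that $\cE^0=0$. The complex summand of $\cE^*$ is acyclic, since $\Delta_K(\omega)\neq0$. For the real summand, $H^1(E,\del E)=0$, and $H^2(E,\del E)$ is spanned by the coboundary of the class on $\del E$ that is $1$ on $\lambda$ and $0$ on $\mu$. This proves (1). For (2), let $R$ be the image of the derivative of $s$ with respect to $(\ell,y)$. It consists of cocycles that are coboundaries in $X$. For (3), a cocycle in $N_D\oplus N_E$ lies in $N_D$, so this subspace is negative. By (2), its dimension is $n^-$.
\end{proof}

\subsection*{A parity count}
Let $\Phi$ be the fixed set of $\bbt$ in $\mathcal U_0$. Shrinking $\mathcal U_0$, we may assume that the action is free off $\Phi$. Over $\cA$ the complex $C^*$ and the bundle $N$ split into real and complex summands, according to $\g=\R\oplus\C$. So does $\cO|_\Phi=\cO^\R\oplus\cO^\C$.

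The real summand of $C^*$ is $C^*(X,\del X;\R)$. Its intersection form is negative semidefinite by Lemma~\ref{lem:abelian}(2), so its radical maps isomorphically to $\cO^\R$. That radical is the image of the derivative of $s|_\Phi$. Hence $\bar s|_\Phi$, as a section of $\cO^\R$, cuts out $\cA$ transversely. The same is then true in each slice where $\phi$ is constant.

The derivative of $\bar s$ normal to $\Phi$, at a point of $\cA$, is the complex linear map
\[
\Lambda_{\phi,u}\colon C^1(X,\del X;\C_{\omega,u})\longrightarrow\cO^\C
\]
induced by the coboundary. Here $\mu$ and $\nu$ act on $\C_{\omega,u}$ by $\omega$ and $u$. For $\phi\neq\phi_0$ we have $H^*(X,\del X;\C_{\omega,u})\cong H^*(D,\del D;\C_\omega)$. By \eqref{eq:generic}, this is concentrated in degree two and negative definite. So the complex summand of $N$ is a complement to the coboundaries, and $\Lambda_{\phi,u}$ is an isomorphism. In particular $\dim\mathcal U_0-\rk\cO=2$.

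Trivialize the source and target of $\Lambda$ over $\cA$. Let $w\in\Z/2$ be the sum of the winding numbers of $\det\Lambda$ around the two boundary circles of $\cA$.

Let $Z_\pm^*$ be the part of $Z_0-\cA$ with $\phi=\phi_\pm$. It is compact, because the circle of fixed points is cut out transversely in that slice. Near $Z^*_\pm$, the quotient of the slice by $\bbt$ is a manifold of dimension $\rk\cO$. Let $\epsilon_\pm\in\Z/2$ be the number of zeros, near $Z_\pm^*/\bbt$, of a small generic perturbation of the induced section. By Lemma~\ref{lem:linear} and \eqref{eq:zeros}, $w$ may be computed with any admissible family over $\cA$, and $\epsilon_\pm$ with any equivariant admissible family over $Z_\pm^*$.

\begin{lem}\label{lem:cobordism}
$\epsilon_++\epsilon_-=w$.
\end{lem}

\begin{proof}
On an invariant tubular neighborhood of $\Phi$, identify $\cO$ with the pullback of $\cO^\R\oplus\cO^\C$. The second component of $\bar s$ vanishes on $\Phi$. Divide it by a positive invariant function that equals the distance to $\Phi$ near $\Phi$. The resulting section extends continuously to the manifold obtained from $\mathcal U_0$ by replacing $\Phi$ with its unit normal sphere bundle. At a unit normal vector $\xi$ over a point of $\cA$, its value is $(0,\Lambda\xi)$.

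The circle acts freely on this manifold. The quotient has dimension $\rk\cO+1$, and the induced section has compact zero set. There are three boundary faces: the two slices $\phi=\phi_\pm$ and the projectivized normal bundle of $\Phi$. There are no zeros where two faces meet, since $\Lambda$ is invertible over $\del\cA$. So, after a generic perturbation, the total number of zeros on the three faces is even.

The slices contribute $\epsilon_\pm$. Since $\bar s|_\Phi$ cuts out $\cA$ transversely, the third face contributes the zeros of $[\xi]\mapsto\Lambda\xi$ over $\cA$. Perturb $\Lambda$ in the interior of $\cA$ so that $\det\Lambda$ has transverse zeros. Each of these gives exactly one zero $[\xi]$, which is transverse, and their number modulo $2$ is $w$.
\end{proof}

\begin{lem}\label{lem:bending}
Fix a sign. If every point of $Z^*_\pm$ is abelian on $\pi_1(E)$, then $\epsilon_\pm=0$.
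\end{lem}

\begin{proof}
Put $\phi=\phi_\pm$. When $(\ell,y)=(1,y_\phi)$, the map $s$ does not depend on $u$, because $u$ commutes with $y_\phi$. Hence
\[
Z^*_\pm=\{(\phi,1,u,y_\phi,z):u\in\bbt,\ z\in Z_D\}
\]
for a compact set $Z_D\subset G^b$ on which $\bbt$ acts freely. The complex $\cV^*$ and its intersection form depend only on $z$.

By Lemma~\ref{lem:abelian}(2), the quantity $\rk d-\dim\Rad$ for $\cV^*$ is constant on $Z_D$. So there is a smooth invariant subbundle $N_D$ of $\cV^2$, over a neighborhood of $Z_D$ in $G^b$, that is admissible along $Z_D$. Let $N_E$ be a fixed invariant complement to $Z^2(\cE)$. By Lemma~\ref{lem:abelian}(3), we may compute $\epsilon_\pm$ using $N_D\oplus N_E$. Then $\bar s=(\bar s_D,\bar s_E)$.

By Lemma~\ref{lem:abelian}(1), $\bar s_E$ is a local diffeomorphism in the variables $(\ell,y)$, so it cuts out $(1,y_\phi)$. On that locus $\bar s_D$ is a section of $\cV^2/N_D$ depending only on $z$. The slice has dimension $\rk\cO+1$, and the extra dimension is accounted for by $u$. So $\cV^2/N_D$ has rank $\dim G^b$, which exceeds $\dim G^b/\bbt$. A small generic equivariant perturbation depending only on $z$ therefore removes all zeros near $Z_\pm^*$.
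\end{proof}

The remaining ingredient is linear, and is proved in Appendix~\ref{app:winding}.

\begin{lem}\label{lem:winding}
If $\delta$ is small enough, then $w=1$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:reps}]
By Lemmas~\ref{lem:cobordism} and~\ref{lem:winding}, one of $\epsilon_\pm$ is nonzero. By Lemma~\ref{lem:bending}, some representation of $\pi_1(X)$ with $\phi=\phi_+$ or $\phi=\phi_-$ is nonabelian on $\pi_1(E)$. Pull it back along $C\to D\to X$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:family} and~\ref{thm:injective}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:injective}]
Write $\pi_1(E_p)=\langle\alpha,\beta\mid\alpha^2=\beta^p\rangle$, and let $g$ lie in the kernel of $\pi_1(E_p)\to\pi_1(C)$. The polynomial $\Delta_{T_p}$ is the $2p$th cyclotomic polynomial, so $e^{i\pi/p}$ is a simple root. Theorem~\ref{thm:reps}, applied for all small $\delta$, gives infinitely many pairwise nonconjugate nonabelian representations $\pi_1(E_p)\to SO(3)$ that kill $g$.

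Each of them lifts to a nonabelian $SU(2)$ representation, since $H^2(E_p;\Z/2)=0$. The lift sends the central element $\alpha^2$ to $\pm1$. So each factors through $\Z/2*\Z/p$, and is conjugate to one of the following representations $\rho_{k,\vartheta}$. The element $\beta$ goes to the rotation through $2\pi k/p$ about a fixed axis, where $0<k<p$. The element $\alpha$ goes to the half-turn about an axis at angle $\vartheta\in[0,\pi]$ to the first.

For some $k$, then, $\rho_{k,\vartheta}(g)=1$ for infinitely many $\vartheta\in[0,\pi]$. The entries of $\rho_{k,\vartheta}(g)$ are entire functions of $\vartheta$. Hence $\rho_{k,\vartheta}(g)=1$ in $SO(3,\C)\cong PSL_2(\C)$ for all complex $\vartheta$. When $\vartheta=ir$ with $r$ large, $\alpha$ and $\beta$ act on hyperbolic $3$-space as rotations of orders $2$ and $p$ about axes at distance $r$. By the ping-pong lemma, this representation is faithful on $\Z/2*\Z/p$. So $g$ is a power of $\alpha^2$. Finally, $\alpha^2$ has infinite order in $H_1(E_p)\cong H_1(C)$, and therefore $g=1$.
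\end{proof}

\begin{prop}\label{prop:key}
Let $q$ be an odd prime, and let $J$ be a knot with $\Delta_J(e^{i\pi/q})\neq0$ and $\sigma_J(e^{i\pi/q})=0$. Then $K_q\#J$ is not topologically negative.
\end{prop}

\begin{proof}
Suppose that $U\succeq K_q\#J$. Adding $T_q\#-J$ to both sides gives $T_q\#-J\succeq T_q'$. Stack this with the cobordism $T_q'\succeq T_q$ of Proposition~\ref{prop:examples}(2). The result is a definite cobordism between $T_q\#-J$ and $T_q$, in whose exterior $\eta_q\subset E_q$ is null-homotopic. By \eqref{eq:eta}, this contradicts Theorem~\ref{thm:injective}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Proposition~\ref{prop:examples} shows that $K_p\in\cF_n\cap\cP_n$. Let $K=\#_p\,n_pK_p$. If every $n_p\leq0$, then $K\in\cN_n$.

Suppose instead that $n_q>0$ for some $q$, and put $J=\#_{p\neq q}\,n_pK_p$. As in \cite{CHH,CH}, we use positivity to discard the extra copies of $K_q$: since $K_q\succeq U$, we have $K\succeq K_q\#J$. If $K$ were topologically negative, then $K_q\#J$ would be too. But Proposition~\ref{prop:examples}(1) shows that $\Delta_J(e^{i\pi/q})\neq0$ and $\sigma_J(e^{i\pi/q})=0$, so this contradicts Proposition~\ref{prop:key}.

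If $K\in\cB_0+\cT$, then both $K$ and $-K$ are topologically negative, and so every $n_p$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n\geq1$. List the odd primes as $p_1,p_2,\dots$, and consider the knots $K_{p_{2j-1}}\#-K_{p_{2j}}$ in $\cF_n$. A nontrivial combination of them, written in terms of the $K_p$, has coefficients of both signs. By Theorem~\ref{thm:family}, neither it nor its inverse is topologically negative. This proves the first assertion.

Now let $J$ be any knot. Near $1\in S^1$, the polynomial $\Delta_J$ has no roots and $\sigma_J$ vanishes. Let $p$ and $q$ be large distinct primes, and put $K=J\#K_p\#-K_q$. Then $K$ lies in the coset $J+\cF_n$. Proposition~\ref{prop:key} applies to $K$ at the prime $p$ and to $-K$ at the prime $q$. So $K$ is neither topologically negative nor topologically positive.
\end{proof}

\appendix

\section{The obstruction cocycle}\label{app:isotropy}

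Here we prove Lemma~\ref{lem:isotropy}. The set of pairs $(\rho',s(\rho')/|s(\rho')|)$ with $s(\rho')\neq0$ is semialgebraic, and $(\rho,v)$ lies in its closure. By the curve selection lemma \cite[Proposition 8.1.13]{BCR}, there is a real analytic arc $\rho(\tau)$ in $\mathcal U$ with $\rho(0)=\rho$ and
\[
s(\rho(\tau))=c\,\tau^kv+O(\tau^{k+1}),\qquad c>0,\quad k\geq1 .
\]
Let $G_k$ be the Lie group of points of $G$ over $\R[\tau]/(\tau^k)$. Modulo $\tau^k$, the arc defines a homomorphism $\pi_1(X)\to G_k$.

We use de Rham cohomology on a thickening of $X$. Choose a smooth manifold $\widehat X$ of high dimension containing $\del X=T^3$ as a closed smooth submanifold, and a homotopy equivalence $X\to\widehat X$ rel $T^3$ that embeds the $1$-skeleton and is smooth on cells of dimension at most two. The homomorphism gives a flat $G_k$-bundle on $\widehat X$.

Since $G_k/G$ is contractible, the structure group reduces to $G$. On $T^3$ the holonomy lies in the points of $\bbt$ over $\R[\tau]/(\tau^k)$, and there we choose the reduction to come from a reduction to $\bbt$. The flat connection then has the form $\nabla+\tau a_1+\dots+\tau^{k-1}a_{k-1}$. Here $\nabla$ is a flat $G$-connection with holonomy $\rho$, and the $a_j$ are $\g_\rho$-valued $1$-forms. On $T^3$ they are closed and take values in $\R\subset\g$.

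Choose one more form $a_k$, again closed and $\R$-valued on $T^3$, and put
\[
\theta=\tau a_1+\dots+\tau^ka_k .
\]
Changing $a_k$ changes the $\tau^k$ term of the holonomy along an edge by the integral of the change over that edge. So we may choose $a_k$ to make the holonomy of $\nabla+\theta$ along every edge agree with $\rho(\tau)$ modulo $\tau^{k+1}$.

The curvature of $\nabla+\theta$ is $\Omega=\tau^k\psi+O(\tau^{k+1})$ for a $2$-form $\psi$ that vanishes on $T^3$. The $\tau^k$ term of the Bianchi identity says that $d_\nabla\psi=0$. The holonomy around the boundary of a $2$-cell $e$ is $1\pm\tau^k\int_e\psi+O(\tau^{k+1})$, where the integral is taken in a $\nabla$-parallel trivialization. So $\pm cv$ is the cellular cocycle obtained by integrating $\psi$. In particular $v\in Z^2_\rho$.

Finally, because $\nabla$ is flat, we have the Chern--Simons identity
\[
\langle\Omega\wedge\Omega\rangle=d\,\bigl\langle\theta\wedge d_\nabla\theta+\tfrac13\,\theta\wedge[\theta\wedge\theta]\bigr\rangle .
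\]
The $3$-form on the right vanishes on $T^3$. Comparing the coefficients of $\tau^{2k}$ shows that $\langle\psi\wedge\psi\rangle$ is zero in $H^4(X,\del X;\R)$. Hence $Q_\rho(v,v)=0$. \qed

\section{The winding number}\label{app:winding}

Here we prove Lemma~\ref{lem:winding}. The idea is to cut $X$ open along $E$, so that the dependence on $u$ appears only in a boundary condition. In this appendix all coefficients are $\C_\omega$, with $\phi\in I$ and trivial holonomy along the edge $\mathrm{pt}\times[0,1]$ of $A$. All dimensions are complex. Put
\[
\wt C^*=C^*(D,A),\qquad \cE^*=C^*(E,\del E),\qquad \cV^*=C^*(D,\del D).
\]
Let $r,r'\colon\wt C^*\to\cE^*$ be the restrictions to $E$ and $E'$. The map $(r,r')$ is onto, with kernel $\cV^*$. Possibly after replacing $u$ by $u^{-1}$, the complex $C^*(X,\del X;\C_{\omega,u})$ is
\[
C_u^*=\ker(r'-ur)\subset\wt C^* .
\]

We have $\cE^0=0$ and $H^3(\cE)=0$, and the Euler characteristic of $\cE^*$ is zero. So $Z^2(\cE)$ is a vector bundle over $I$ of rank $a=\dim\cE^1$. Over $\C[t^{\pm1}]$, the module $H^2(E,\del E)$ is the Alexander module of $K$. Hence the determinant of $d\colon\cE^1\to Z^2(\cE)$ is $\Delta_K(\omega)$ times a nowhere zero function.

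\subsection*{A form on the cut-open complex}
Choose an equivariant diagonal approximation for the infinite cyclic cover of $D$ that preserves subcomplexes and is the same over $E$ and $E'$. Let $\wt Q$ be the Hermitian part of the form $\langle v\cup\bar v',[D]\rangle$ on $\wt C^2$. On the cocycles of $C_u^2$ it is the intersection form of $X$. For $c\in\cE^1$ and $v\in Z^2(\cE)$, let $\gamma(c,v)$ be the average of $\langle c\cup\bar v,[E]\rangle$ and the conjugate of $\langle v\cup\bar c,[E]\rangle$. Orient $E$ so that $\del[D]=[E']-[E]$ modulo $A$. The Leibniz rule gives
\begin{equation}\label{eq:stokes}
\wt Q(dc,v)=\gamma(r'c,r'v)-\gamma(rc,rv)\qquad\text{for }c\in\wt C^1,\ v\in Z^2(\wt C).
\end{equation}

We can arrange that $\gamma$ is a perfect pairing. If $c$ is a cocycle, then $\gamma(c,\cdot)$ vanishes on coboundaries, and $\gamma$ induces the Poincar\'e pairing of $H^1(\cE)$ with $H^2(\cE)$. That pairing is perfect, because $\del E$ is acyclic. Now add $\kappa(|r'v|^2-|rv|^2)$ to $\wt Q(v,v)$, where $\kappa>0$. This does not change $\wt Q$ on $C_u^2$. It preserves \eqref{eq:stokes} if we add $\kappa\langle dc,v\rangle$ to $\gamma(c,v)$. At $\phi_0$ the new $\gamma$ is block triangular with respect to $\ker d\subset\cE^1$ and $d\cE^1\subset Z^2(\cE)$, and both diagonal blocks are invertible when $\kappa$ is large. Fix such a $\kappa$, and shrink $\delta$ so that $\gamma$ is perfect throughout $I$.

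Put $q(c,c')=\gamma(c,dc')$. By \eqref{eq:stokes},
\begin{equation}\label{eq:q}
\wt Q(dc,dc')=q(r'c,r'c')-q(rc,rc'),
\end{equation}
so $q$ is a Hermitian form on $\cE^1$. Its determinant is real, and vanishes at $\phi_0$ to the same odd order as $\Delta_K$. So it changes sign there. If $k_\pm$ is the number of positive eigenvalues of $q$ at $\phi_\pm$, then
\begin{equation}\label{eq:odd}
k_++k_-\equiv1\pmod 2 .
\end{equation}

\subsection*{An admissible family independent of $u$}
We claim that the radical of $\wt Q$ on $Z^2(\wt C)$ is $d\cV^1$. Let $v$ lie in the radical. Since $\gamma$ is perfect, \eqref{eq:stokes} shows that $rv=r'v=0$. So $v$ is a cocycle of $\cV^*$ that pairs trivially with $H^2(\wt C)=H^2(D)$, and duality gives $v\in d\cV^1$. The reverse inclusion is clear.

The radical therefore has dimension $\dim\cV^1-\dim H^1(\cV)$. By duality $\dim H^3(\wt C)=\dim H^1(\cV)$, and $H^j(\wt C)=0$ for $j\geq4$. So the rank of $d$ on $\wt C^2$ is also a constant minus $\dim H^1(\cV)$. Lemma~\ref{lem:linear} now gives a continuous admissible family $\wt N\subset\wt C^2$ over $I$.

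We compute its rank at $\phi_+$, where $\cE^*$ is acyclic. Let $m$ be the number $n^-$ for $\cV^*$, and let $e$ be the rank of $d$ on $\cE^2$, so that $\dim\cE^2=a+e$. We have $Z^2(\wt C)=Z^2(\cV)+d\wt C^1$. These two subspaces are orthogonal by \eqref{eq:stokes}, and the second has negative index $a$ by \eqref{eq:q}. Hence $\wt N$ has rank $m+a+2e$. By Lemma~\ref{lem:abelian}, admissible subspaces of $C_u^2$ have dimension $m+e$ at $\phi_+$, and hence at all points of $\cA$. The difference $a+e$ is the codimension of $C^2_u$ in $\wt C^2$.

Thus $N_u=\wt N\cap C_u^2$ is a negative subspace of dimension at least $m+e$. It follows that $N_u$ is admissible and that $\wt N+C_u^2=\wt C^2$. In particular $N_u$ varies continuously over $\cA$, and $C^2_u/N_u\cong\wt C^2/\wt N$.

\subsection*{The computation}
Use the family $N_u$ to compute $w$. Then $\Lambda_{\phi,u}$ is the restriction to $C^1_u$ of the map $\wt\Lambda\colon\wt C^1\to\wt C^2/\wt N$ induced by $d$. So, in suitable trivializations, $\det\Lambda_{\phi,u}$ is the determinant of
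\[
(\wt\Lambda,\ r'-ur)\colon\ \wt C^1\longrightarrow(\wt C^2/\wt N)\oplus\cE^1 .
\]
Here the bundles and the map $\wt\Lambda$ do not depend on $u$.

At $\phi_\pm$ the map $\wt\Lambda$ is onto, since $\Lambda$ is. Its kernel $P$ has dimension $a$. The winding number at $\phi_\pm$ is that of $u\mapsto\det\bigl((r'-ur)|_P\bigr)$. Since $\wt C^0=0$ and $H^1(\wt C)=0$, each nonzero $c\in P$ gives a nonzero cocycle $dc\in\wt N$. By \eqref{eq:q},
\[
q(r'c,r'c)-q(rc,rc)<0 .
\]
So $(r,r')$ identifies $P$ with a maximal negative definite subspace of $(\cE^1\oplus\cE^1,\,-q\oplus q)$.

On any such subspace, the map $(c,c')\mapsto c'-uc$ is invertible for all $|u|=1$. These subspaces form a connected space, so the winding number is the same for all of them. Take the subspace $\cE_+\oplus\cE_-$, where $\cE_+$ and $\cE_-$ are the sums of the positive and of the negative eigenspaces of $q$. For it the determinant is a constant times $u^{k_\pm}$. Hence $w=k_++k_-$, and $w=1$ by \eqref{eq:odd}. \qed

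\end{document}
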